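\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\dimhyp{\dim_{\rm hyp}}

\begin{document}

\title[Wild attractors and hyperbolic dimension]
{Wild attractors and hyperbolic dimension for real polynomials with simple critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct topologically mixing polynomial interval maps for which every orbit outside a set of arbitrarily small Hausdorff dimension converges to a minimal Cantor set. The maps are compositions of quadratic polynomials, and none of their iterates has a degenerate critical point. So wild attractors need neither a high critical order nor connections between critical points. We compute the hyperbolic dimension of these maps asymptotically. Its values are dense in $[0,1]$, and the geometric pressure can have its phase transition at an arbitrarily high temperature.
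\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper asks how dissipative a smooth, topologically mixing interval map can be. The maps we use are compositions of a large number $d$ of quadratic polynomials:
\begin{equation}\label{eq:f}
f=\Lambda_{d+1}^{-1}\,Q_d\circ\dots\circ Q_1,\qquad Q_i(x)=1-a_ix^2 .
\end{equation}
Each $a_i$ will be close to the Chebyshev value $2$, and the constant $\Lambda_{d+1}$ will be roughly $4^d$.

For a transitive interval map, a residual set of points has a dense orbit. A Cantor set which nevertheless attracts a set of positive Lebesgue measure is called a \emph{wild attractor}. Milnor \cite{Mil} asked whether such sets exist, and Bruin, Keller, Nowicki \& van Strien \cite{BKNS} found them in Fibonacci maps of high critical order. The strength of the dissipation can be measured by the \emph{hyperbolic dimension}
\[
\dimhyp(f):=\sup\{\dim_H H: H \text{ is compact, invariant and free of critical points}\}.
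\]
Bruin \& Todd \cite{BT1} computed this number for a countably piecewise linear model $F_\lambda$ of the induced Fibonacci map, which had been studied by Stratmann \& Vogt \cite{SV}. In the dissipative range $\lambda>\frac12$ they obtained $-\log4/\log[\lambda(1-\lambda)]$, which runs through all of $(0,1)$. The slopes of $F_\lambda$ can be prescribed freely, whereas the small scale geometry of a polynomial is dictated by finitely many critical orbits. Our first theorem shows that polynomials approximate the whole range of the model all the same.

Recall that $f:T\to T$ is \emph{topologically exact} if every non-degenerate subinterval is mapped onto $T$ by some iterate.

\begin{maintheorem}\label{thm:A}
For every $s\in[0,1]$ and $\eps>0$ there are a real polynomial $f$, a compact interval $T=f(T)$ and an invariant Cantor set $A\subset T$ with the following properties.
\begin{enumerate}
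\item[(a)] $f:T\to T$ is topologically exact. All critical points of $f$ are real and simple, and no iterate of $f$ maps a critical point to a critical point.
\item[(b)] $f:A\to A$ is minimal and uniquely ergodic, and $A$ contains a critical point.
\item[(c)] The exceptional set $E:=\{x\in T:\omega(x)\ne A\}$ satisfies
\[
s-\eps<\dimhyp(f|_T)\le\dim_H E<\min\{s+\eps,1\}.
\]
\end{enumerate}
\end{maintheorem}

In particular $A$ is a wild attractor, and every orbit starting in $T\setminus E$ is equidistributed for the invariant measure $\mu_A$ on $A$. For $s=0$, the residual set of points with a dense orbit has dimension less than $\eps$.

Unimodal maps with a quadratic critical point have no wild attractor, by Lyubich \cite{Lyu}; see also \cite{GSS,Shen}. The smooth examples we know of all rely on a degenerate critical point: the unimodal maps of \cite{BKNS,Br}, the computer-assisted example of order $5.1$ of Dudko \& Gaidashev \cite{DG}, and the symmetric bimodal maps of Ji \cite{Ji}. It was remarked in \cite{BKNS} that a high order can be imitated by mapping many quadratic critical points onto one another; see the discussion in \cite{Ji}. Part (a) excludes this, since all iterates of $f$ have simple critical points. We are also not aware of any earlier transitive smooth interval maps with non-flat critical points, of whatever order, whose hyperbolic dimension is close to $0$.

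Theorem~\ref{thm:A} follows from an asymptotic formula. The integer $L$ in it plays the role of $\lambda$: it is the number of levels that a critical orbit falls back in the induced system. Put
\[
s(d,L):=\frac{L\log 2}{L\log 2+\log d}.
\]

\begin{maintheorem}\label{thm:B}
Fix $\kappa>0$. For every sufficiently large $d$ and every integer $1\le L\le\kappa\log d$, there is a polynomial \eqref{eq:f} satisfying (a) and (b) of Theorem~\ref{thm:A}, with
\[
s(d,L)-o(1)\le\dimhyp(f|_T)\le\dim_HE\le s(d,L)+o(1)
\]
as $d\to\infty$, uniformly in $L$. For $L=1$ we have $\dim_HE=O(1/\log d)$.
\end{maintheorem}

The \emph{geometric pressure} of $f|_T$ is
\[
P(t):=\sup\Big\{h(\mu)-t\int\log|f'|\,d\mu:\ \mu \text{ an invariant probability on } T\Big\}.
\]
For transitive multimodal maps, it is smooth with a unique equilibrium state on an interval of values of $t$ whose right endpoint is positive \cite{IT}. The next result shows that this endpoint can be arbitrarily close to $0$.

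\begin{corollary}\label{cor:pressure}
For the maps of Theorem~\ref{thm:B} there is $t_1=s(d,L)+o(1)$ such that $P(t)>0$ for $t<t_1$ and $P(t)=0$ for $t\ge t_1$. Hence the locations of phase transitions of mixing polynomial interval maps are dense in $[0,1]$.
\end{corollary}

Since $f$ is a composition of quadratic maps, we also find that Lyubich's theorem does not survive periodic forcing.

\begin{corollary}\label{cor:logistic}
For every large $d$ there is a $d$-periodic sequence $p_n\in(0,4]$ such that the period map of $x_{n+1}=p_nx_n(1-x_n)$ has the following property. The $\omega$-limit set is an interval for a residual set of initial points in $[0,1]$, and it is a fixed minimal Cantor set for all initial points outside a set of dimension $O(1/\log d)$.
\end{corollary}

The mechanism is as follows. We find a chain of intervals $I_1,I_2,\dots$ which shrink to the $d$ critical points in cyclic order. Each $I_n$ is folded over $I_{n+1}$ by an almost Chebyshev map. The fold overshoots slightly, as in Johnson's almost restrictive intervals \cite{Jo}, so $I_n$ has a tiny central hole. A point in the hole needs almost $d$ further folds to get far from the chain. By then the chain has nearly completed a circuit of the critical points, so the point loses at most $L$ levels. This loss costs a factor $d$ in the derivative. Regaining $L$ levels offers $2^L$ branches of slope about $2^L$. The balance $2^L(2^Ld)^{-t}=1$ gives $t=s(d,L)$.

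Our method needs $d$ to be large. It does not decide whether cubic polynomials can have wild attractors, nor whether every number in $(0,1)$ is exactly the hyperbolic dimension of a mixing polynomial.

The paper is organised as follows. In Section~\ref{sec:chain} we define the chain of folds and select the parameters by a topological argument. Section~\ref{sec:holes} computes the size and shape of the holes. In Section~\ref{sec:induced} we pass to an infinitely branched induced map, and in Section~\ref{sec:size} we use it to estimate dimensions. Section~\ref{sec:attractor} treats the topological dynamics and completes the proofs of Theorems~\ref{thm:A} and~\ref{thm:B} and of Corollary~\ref{cor:logistic}. Corollary~\ref{cor:pressure} is proved in Section~\ref{sec:pressure}.

\section{A chain of folds for $f$}\label{sec:chain}

In this section we choose the parameters in \eqref{eq:f}. Throughout, $\kappa$ is fixed, $d$ is large and $1\le L\le\kappa\log d$. The constants $c,C>0$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $\kappa$. A constant $C_d$ may also depend on $d$. The symbol $o(\cdot)$ refers to $d\to\infty$ and is uniform in $L$, the levels, the points and the parameters. We set
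\[
\eta=1/100,\qquad \delta=e^{-d/3}.
\]

\subsection{Definition of the folds}

Take $a_1=2$. Let $q_i=Q_i$ for $i<d$ and $q_d=Q_d/\Lambda_{d+1}$. On $\R\times\Z/d\Z$ define
\[
g(x,i)=(q_i(x),i+1),
\]
with critical points $c_i=(0,i)$. We identify $\R\times\{1\}$ with $\R$, so that $f=g^d$ there.

For each \emph{level} $m\ge1$ we will define a chart $\iota_m(x)=(r_mx,\,m\bmod d)$, a time $S_m$ and an even polynomial $Q_m$ such that
\begin{equation}\label{eq:conj}
g^{S_m}\circ\iota_m=\iota_{m+1}\circ Q_m,\qquad Q_m(0)=1 .
\end{equation}
We start with $r_m=S_m=1$ for $m\le d$ and $r_{d+1}=1/\Lambda_{d+1}$. For $m>d$ we write
\[
\Lambda_m=|r_{m-d}/r_m|,\qquad \sigma_m=\log\Lambda_m .
\]
So the point with coordinate $x$ at level $m$ has coordinate $\pm x/\Lambda_m$ at level $m-d$. The sign is immaterial because all the folds are even.

For $n\ge1$ put
\[
\ell_n=\min\{L,\lceil (n-1)/d\rceil\},\qquad \nu=\nu(n)=n-\ell_n,\qquad M=M(n)=\nu+d .
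\]
Then $\nu(1)=1$, and $1\le\nu(n)<n$ for $n\ge2$. Suppose that $Q_1,\dots,Q_{n+d-1}$ and $r_1,\dots,r_{n+d}$ are known, and let
\[
R_n(y)=Q_n\circ\dots\circ Q_\nu\big(\Lambda_M^{-1}\,Q_{M-1}\circ\dots\circ Q_{n+1}(y)\big).
\]
This is an iterate of $g$ written in the chart $\iota_{n+1}$. Provided $R_n(1)\ne0$, we define
\begin{equation}\label{eq:rec}
Q_{n+d}(x)=\frac{R_n\big(Q_n(x/\Lambda_{n+d})\big)}{R_n(1)},\qquad r_{n+d+1}=r_{n+1}R_n(1).
\end{equation}
Then \eqref{eq:conj} holds for $m=n+d$, with
\begin{equation}\label{eq:times}
S_{n+d}=\sum_{m=n}^{M-1}S_m+\sum_{m=\nu}^{n}S_m\ \ge\ 2S_n .
\end{equation}
Write $Q_m(x)=1-\psi_m(x^2)$ and $a_m=\psi_m'(0)$.

\begin{definition}
For $m>d$, the fold $Q_m$ is \emph{regular} if there is a closed symmetric interval $J_m$ with $Q_m(\partial J_m)=\{-\frac45\Lambda_{m+1}\}$, such that $\psi_m'(x^2)>0$ and
\begin{equation}\label{eq:reg}
\Big|\log\frac{\psi_m'(x^2)}{a_m}\Big|\le 21\,\frac{1-Q_m(x)}{\Lambda_{m+1}}\qquad\text{for all }x\in J_m .
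\end{equation}
For $m\le d$, where $\psi_m$ is linear, we put $J_m=\R$ and also call $Q_m$ regular. We write $B_m$ for the inverse of $Q_m|_{J_m\cap[0,\infty)}$.

A parameter $(a_2,\dots,a_d,\sigma_{d+1})$ is \emph{$n$-admissible} if $Q_m$ is defined and regular with $|a_m-2|\le\eta$ for all $m\le n+d-1$, and $1.2d\le\sigma_m\le1.6d$ for all $d<m\le n+d$.
\end{definition}

For an admissible parameter and $m>d$ we have $|J_m|\asymp\Lambda_{m+1}^{1/2}\le e^{0.8d}$. By \eqref{eq:reg},
\begin{equation}\label{eq:affine}
\psi_m'=a_me^{O(\delta)}\ \text{ on }[0,x^2],\qquad\text{if } x\in J_m \text{ and } |Q_m(x)|=O(e^{0.8d}).
\end{equation}
In particular, this estimate holds whenever $x\in J_m$ and $Q_m(x)\in J_{m+1}$.

\subsection{Choice of the parameters}

Given $y\in[-0.9,0.9]$, define successively
\begin{equation}\label{eq:pull}
\begin{aligned}
y_{n+1}&=y, & y_m&=B_m(y_{m+1}) && (m=n,\dots,\nu),\\
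x_M&=\Lambda_My_\nu, & x_m&=B_m(-x_{m+1}) && (m=M-1,\dots,n+1).
\end{aligned}
\end{equation}
Put $G_n(y)=x_{n+1}$, so that $R_n\circ G_n=\mathrm{id}$, and put $D_n=1/|G_n'(0)|$.

\begin{lemma}\label{lem:G}
For $n$-admissible parameters, $G_n$ is a well-defined diffeomorphism of $[-0.9,0.9]$ onto its image. It depends continuously on the parameter, and its orientation does not. Moreover:
\begin{enumerate}
\item[(a)] $|G_n''/G_n'|\le20$ on $[-0.8,0.8]$;
\item[(b)] $1.3d\le\log D_n\le1.5d$;
\item[(c)] $G_n<1$ if $a_{n+1}=2+\eta$, and $G_n>1$ if $a_{n+1}=2-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:affine}, $y_m=(1+o(1))\sqrt{(1-y_{m+1})/a_m}$. Hence $0.1\le y_m\le0.978$ for $\nu\le m\le n$, and $y_m\le0.7$ for $\nu\le m<n$. So $x_{M-1}$ is defined: either $y_\nu<\frac45$, or $n=1$ and $J_{M-1}=\R$. We have $x_{M-1}\asymp\Lambda_M^{1/2}\le e^{0.8d}$.

For $m<M-1$, induction and \eqref{eq:affine} give
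\[
x_m=\sqrt{(1+x_{m+1})/a_m'},\qquad a_m'=a_me^{O(\delta)} .
\]
Therefore $0.99\le x_m\le\max\{2,\sqrt{x_{m+1}}\}$, and
\begin{equation}\label{eq:contract}
|x_m-1|=\frac{|x_{m+1}-1+2-a_m'|}{a_m'(1+x_m)}\le\frac{|x_{m+1}-1|+\eta+o(1)}{3.9}.
\end{equation}
It follows that $|x_m-1|\le\eta/2$ for $n<m\le M-C\log d$. This applies to $x_{n+2}$, and the formula for $x_{n+1}$ then gives (c).

None of the points in \eqref{eq:pull} at which a fold is evaluated is critical, and each $B_m$ is decreasing. This proves the first assertions of the lemma.

We have $|Q_m'(x_m)|=2(1+x_{m+1})/x_m$ up to a factor $e^{O(\delta)}$ when $m<M-1$, and up to a bounded factor when $m=M-1$. Also $|Q_m'(y_m)|\asymp1$. Hence
\[
|R_n'(x_{n+1})|=e^{O(L)}\,\frac{y_\nu}{x_{n+1}}\prod_{m=n+2}^{M}2\Big(1+\frac1{x_m}\Big).
\]
There are $d-O(\log d)$ factors in $[3.99,4.02]$, and the other $O(\log d)$ factors lie in $[2,5]$. This gives (b).

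Finally, $R_n$ is a composition of quadratic and affine maps, so it has negative Schwarzian derivative. Thus $v=|G_n'|^{-1/2}$ is positive and concave on $[-0.9,0.9]$. On $[-0.8,0.8]$ this implies $|v'/v|\le10$, which is (a).
\end{proof}

We select the parameters with a standard covering argument, in the spirit of \cite{ZG}. Let $K$ be a compact metric space and $\phi:K\to[-1,1]^d$ a continuous map. Call $(K,\phi)$ \emph{spanning} if every continuous $u:K\to\R^d$ with $\pm u_i\ge0$ on $\{\phi_i=\pm1\}$ for all $i$ has a zero. In that case $K\ne\emptyset$. The property is unaffected by permuting the $\phi_i$ or changing their signs. The Poincar\'e--Miranda theorem \cite{Mir} says that the cube with the identity map is spanning.

\begin{lemma}\label{lem:span}
Let $(K,\phi)$ be spanning, and let $\tilde\phi:K\to\R^d$ be continuous with $\pm\tilde\phi_i\ge1$ on $\{\phi_i=\pm1\}$ for all $i$. Put $\tilde K=\tilde\phi^{-1}([-1,1]^d)$. Then $(\tilde K,\tilde\phi)$ is spanning.
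\end{lemma}

\begin{proof}
Let $u$ on $\tilde K$ satisfy the sign conditions for $\tilde\phi$. By Tietze's theorem, extend $u_i$ from $\tilde K\cap\{\tilde\phi_i=1\}$ to a non-negative function on $\{\tilde\phi_i\ge1\}$, and add $\tilde\phi_i-1$ to it. Proceed symmetrically on $\{\tilde\phi_i\le-1\}$, and then extend to all of $K$. The extension satisfies the sign conditions for $\phi$, so it has a zero. Since $u_i\ne0$ wherever $|\tilde\phi_i|>1$, this zero lies in $\tilde K$.
\end{proof}

\begin{proposition}\label{prop:exist}
There is a parameter which is $n$-admissible for all $n$, and for which
\begin{equation}\label{eq:pinned}
G_n(R_n(1))=1,\qquad Q_n(J_{n+d}/\Lambda_{n+d})\subset G_n([-0.8,0.8])\qquad\text{for all }n .
\end{equation}
For $x\in J_{n+d}$, each fold $Q_m$ occurring in \eqref{eq:rec} is evaluated at a point of $J_m$.
\end{proposition}

\begin{proof}
We construct nested compact sets $K_n$ of $n$-admissible parameters such that $K_n$ is spanning for the coordinates
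\[
(a_{n+1},\dots,a_{n+d-1},\sigma_{n+d}).
\]
Here $[2-\eta,2+\eta]$ and $[1.2d,1.6d]$ are identified affinely with $[-1,1]$. For $K_1$ we take the whole cube of $1$-admissible parameters.

Suppose $K_n$ is given. Choose $\varsigma=\pm1$ so that $z\mapsto G_n(\varsigma z)$ is increasing, and put $\Lambda^*=\Lambda_{n+d}^2/D_n\ge e^{0.9d}$. Let $z$ be the point of $[1/(2\Lambda^*),\,2/\Lambda^*]$ which minimises $|G_n(\varsigma z)-1|$. Then $z$ is a continuous function on $K_n$, and so are
\[
\alpha=\frac{a_n}{z\,|G_n'(\varsigma z)|\,\Lambda_{n+d}^2}=(1+o(1))\frac{a_n}{z\Lambda^*}
\]
and
\begin{equation}\label{eq:tau}
\tau=-\log z=2\sigma_{n+d}-\log D_n+O(1).
\end{equation}

We check the faces, using Lemma~\ref{lem:G}.
\begin{itemize}
\item If $a_{n+1}=2+\eta$, then $z=2/\Lambda^*$ and $\alpha<1.1$.
\item If $a_{n+1}=2-\eta$, then $z=1/(2\Lambda^*)$ and $\alpha>3.9$.
\item If $\sigma_{n+d}=1.2d$, then $\tau\le1.1d+O(1)$.
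\item If $\sigma_{n+d}=1.6d$, then $\tau\ge1.7d-O(1)$.
\end{itemize}
By Lemma~\ref{lem:span}, the set
\[
K_{n+1}=K_n\cap\{|\alpha-2|\le\eta,\ 1.2d\le\tau\le1.6d\}
\]
is spanning for $(a_{n+2},\dots,a_{n+d-1},\alpha,\tau)$.

On $K_{n+1}$ the minimiser $z$ is an interior point, so $G_n(\varsigma z)=1$ and $R_n(1)=\varsigma z$. Thus $Q_{n+d}$ is defined, and \eqref{eq:rec} gives $\sigma_{n+d+1}=\tau$ and $a_{n+d}=\alpha$.

It remains to check regularity. Write $\Lambda=\Lambda_{n+d}$, and let
\[
J_{n+d}=\{x:\ x/\Lambda\in J_n,\ Q_n(x/\Lambda)\ge G_n(-0.8\varsigma)\}.
\]
Note that $1-G_n(-0.8\varsigma)\asymp1/D_n$. For $x\in J_{n+d}$ and $w=Q_{n+d}(x)$ we have $Q_n(x/\Lambda)=G_n(\varsigma zw)$. So $w=-\frac45\Lambda_{n+d+1}$ at the endpoints, and
\[
\frac{\psi_{n+d}'(x^2)}{a_{n+d}}=\frac{G_n'(\varsigma z)}{G_n'(\varsigma zw)}\cdot\frac{\psi_n'(x^2/\Lambda^2)}{a_n}.
\]
The logarithm of the first factor has modulus at most $20z(1-w)$. Since $1-Q_n(x/\Lambda)\le Cz(1-w)/D_n$, the logarithm of the second has modulus at most $z(1-w)$. This is \eqref{eq:reg}.

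Any parameter in $\bigcap_nK_n$ is as required. The last assertion follows from \eqref{eq:pull} and the definition of $J_{n+d}$.
\end{proof}

We fix such a parameter for the rest of the paper.

\section{The geometry of the holes}\label{sec:holes}

We now turn the coarse bounds of Section~\ref{sec:chain} into sharp ones.

By \eqref{eq:contract}, the map $x\mapsto B_m(-x)$ sends $[1-\eta/2,1+\eta/2]$ into itself. Its derivative is at most $1/3.9$ on $[0.99,2]$. So there is a unique sequence $b_m\in[1-\eta/2,1+\eta/2]$ with $Q_m(b_m)=-b_{m+1}$. Put
\[
I_m=[-b_m,b_m].
\]
Compare $(b_m)$ with the pullback \eqref{eq:pull} of $y=R_n(1)$. That pullback starts at $x_M>b_M$, falls below $2$ within $O(\log d)$ steps, and ends at $x_{n+1}=1$ by \eqref{eq:pinned}. Monotonicity and contraction give
\[
1-e^{-d}<b_{n+1}<1 .
\]
The same holds for $b_1$, because $a_1=2$. Since $\psi_m(b_m^2)=1+b_{m+1}$, we get $a_m=2+O(\delta)$. Thus $Q_m(x)=1-2x^2+o(1)$ on bounded sets.

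The fold $Q_n$ overshoots $I_{n+1}$ on the \emph{hole} $(-h_n,h_n)$, where
\[
Q_n(h_n)=b_{n+1},\qquad h_n^2\asymp1-b_{n+1}<e^{-d}.
\]
Seen from level $n$, the intervals $I_{n+d}$ and $J_{n+d}$ have radii
\[
i_n=\frac{b_{n+d}}{\Lambda_{n+d}},\qquad j_n=\frac{|J_{n+d}|}{2\Lambda_{n+d}} .
\]
The hole is sent back to level $\nu(n)$ by
\[
\Gamma_n(x)=\Lambda_M^{-1}\,|Q_{M-1}\circ\dots\circ Q_n(x)|,\qquad 0\le x\le h_n .
\]
By monotonicity, the intermediate images of $x$ lie between the boundary of $I_m$ and the critical orbit, so they lie in $J_m$. Hence $\Gamma_n$ decreases from $u_n:=\Gamma_n(0)$ to $i_\nu$. The number $u_n$ is the point $y_\nu$ in \eqref{eq:pull} for $y=R_n(1)=o(1)$. Iterating $y\mapsto\sqrt{(1-y)/2}$ from $0$ shows that
\begin{equation}\label{eq:u}
0.38\le u_n\le0.71\ \text{ for all } n,\qquad u_2<0.39,\qquad u_1>0.7 .
\end{equation}

We measure derivatives in the Chebyshev metrics $\rho_m(x)|dx|$, where $\rho_m(x)=|x^2-b_m^2|^{-1/2}$. We have
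\[
Q_m(x)-b_{m+1}=\psi_m(h_m^2)-\psi_m(x^2),\qquad Q_m(x)+b_{m+1}=\psi_m(b_m^2)-\psi_m(x^2).
\]
By the mean value theorem, for $x\in J_m$,
\begin{equation}\label{eq:cheb}
|Q_m'(x)|\,\frac{\rho_{m+1}(Q_m(x))}{\rho_m(x)}=\frac{2|x|}{\sqrt{|x^2-h_m^2|}}\cdot
\begin{cases} e^{O(\delta)}&\text{if }Q_m(x)\in J_{m+1},\\ e^{O(1)}&\text{always.}\end{cases}
\end{equation}

An \emph{outer orbit} is a sequence $x_k,\dots,x_m$ with $x_l\in J_l\setminus I_l$ and $x_{l+1}=Q_l(x_l)$ for $k\le l<m$. Along an outer orbit, \eqref{eq:cheb} gives
\begin{equation}\label{eq:outer}
\Big|\frac{dx_m}{dx_k}\Big|\,\frac{\rho_m(x_m)}{\rho_k(x_k)}\asymp\big(2e^{O(\delta)}\big)^{m-k}.
\end{equation}
Write $|x_l|=b_l\cosh\theta_l$, so that $\theta_l$ is the $\rho_l$-distance from $x_l$ to $I_l$. Integrating \eqref{eq:cheb}, we get
\begin{equation}\label{eq:double}
\theta_{l+1}=2e^{O(\delta)}\theta_l\qquad\text{as long as }x_{l+1}\in J_{l+1}.
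\end{equation}

\begin{lemma}\label{lem:geometry}
The following hold for all $n\ge1$.
\begin{enumerate}
\item[(a)] $\Lambda_{n+d}=4^dd^{O(1)}$, \ $h_n\asymp d\,2^{\ell_n-d}$ \ and \ $j_n^2\asymp h_n^2\,2^{-\ell_n}/d$.
\item[(b)] For $0\le x\le h_n$,
\[
\log_2\Gamma_n(x)=-2d\Big(1-\sqrt{1-x^2/h_n^2}\Big)+o(d).
\]
\item[(c)] Let $0<|x|<h_n$, and let $x_{n+1}=Q_n(x),\dots,x_m$ be an outer orbit with $m=M+k$, $k\ge0$. If $y=|x_m|/\Lambda_m\ge2^{-3d/2}$, then
\[
\Big|\frac{dy}{dx}\Big|\asymp d\,\big(2e^{O(\delta)}\big)^k\,\frac{y}{h_n}\cdot\frac{|x|}{\sqrt{h_n^2-x^2}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le x<h_n$. Integrating \eqref{eq:cheb} over $[x,h_n]$, where $\rho_n=1+o(1)$, gives $\theta_{n+1}=(2+o(1))\sqrt{h_n^2-x^2}$. Apply \eqref{eq:double} up to level $M-1$, and then use $|x_M|\asymp x_{M-1}^2\asymp e^{2\theta_{M-1}}$. This yields
\begin{equation}\label{eq:profile}
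\log|x_M|=(1+o(1))\,2^{d-\ell_n}\sqrt{h_n^2-x^2}+O(1).
\end{equation}
For $x=0$ the left side is $\sigma_M+O(1)$. Hence
\begin{equation}\label{eq:h}
2^{d-\ell_n}h_n=(1+o(1))\,\sigma_M\asymp d .
\end{equation}

Next we compute $D_n\asymp|R_n'(1)|$. We have $\rho_{n+1}(1)\asymp1/h_n$, and the outer orbit of $1$ ends at a point with $\rho_M\asymp1/\Lambda_M$. By \eqref{eq:outer}, the map $\Lambda_M^{-1}Q_{M-1}\circ\dots\circ Q_{n+1}$ has derivative of size $\asymp2^{d-\ell_n}/h_n$ at $1$. The remaining $\ell_n+1$ folds contribute a factor $\asymp2^{\ell_n}$ by \eqref{eq:cheb}. So
\[
D_n\asymp2^d/h_n=4^dd^{O(1)}.
\]
The definition of $J_{n+d}$ gives $j_n^2\asymp1/D_n$, which is the estimate for $j_n$.

By \eqref{eq:tau}, the numbers $e_m=\sigma_m-d\log4$ satisfy $e_{m+1}=2e_m+O(\log d)$. They form a bounded sequence, so $e_m=O(\log d)$. This finishes (a). Part (b) follows from \eqref{eq:profile}, \eqref{eq:h} and (a).

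In (c) we have $\rho_n(x)\asymp1$ and $\rho_m(x_m)\asymp1/|x_m|$. So \eqref{eq:cheb} and \eqref{eq:outer} give
\[
\Big|\frac{dy}{dx}\Big|\asymp\frac{|x|}{\sqrt{h_n^2-x^2}}\,\big(2e^{O(\delta)}\big)^{d-\ell_n+k}\,y .
\]
Now use \eqref{eq:h}.
\end{proof}

In particular $i_n<j_n<h_n/2$, and both $j_n$ and $h_n$ are of the form $2^{-d}d^{O(1)}$. The sequence $\ell_n$ is non-decreasing and $\ell_{\nu(n)}\ge\ell_n-1$, so
\begin{equation}\label{eq:slow}
h_{n'}\ge c\,h_n\qquad\text{for all }n'\ge\nu(n).
\end{equation}

\section{An induced map with infinitely many branches}\label{sec:induced}

In this section we define a map $F$ on the disjoint union of the intervals $I_n$ and estimate its expansion. It is our counterpart of $F_\lambda$. For $x\in I_n$ there are four cases.

\begin{description}
\item[Bands] If $h_n\le|x|\le b_n$, then $F(x)=Q_n(x)\in I_{n+1}$.
\item[Core] If $|x|\le i_n$, then $F(x)=\iota_{n+d}^{-1}\iota_n(x)\in I_{n+d}$.
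\item[Collar] If $i_n<|x|\le j_n$, start an outer orbit at $x_{n+d}=\iota_{n+d}^{-1}\iota_n(x)$.
\item[Hole] If $j_n<|x|<h_n$, start an outer orbit at $x_{n+1}=Q_n(x)$.
\end{description}

In the last two cases, follow the outer orbit until the first $m$ with $x_m\notin J_m$. Such an $m$ exists by \eqref{eq:double}. Put
\[
n'=m-d,\qquad F(x)=\iota_{n'}^{-1}\iota_m(x_m)=\pm x_m/\Lambda_m .
\]
In the collar $n'=n+k$ with $k\ge1$. In the hole $n'=\nu(n)+k$ with $k\ge0$. In both cases
\begin{equation}\label{eq:landing}
j_{n'}<|F(x)|\le\tfrac45 ,
\end{equation}
so $F(x)\in I_{n'}$. The upper bound holds by the definition of $J_{m-1}$ if $m-1>d$. If $m-1=d$, then $m=M$ and it follows from \eqref{eq:u}.

For each $n$, each case and each $k$, the corresponding points form at most two intervals, on which $F$ is monotone. We call these the \emph{branches} of $F$. Read through the charts, each branch is an iterate of $g$, and this iterate is trivial only on the core. One step of $F$ lowers the level by at most $L$.

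Let $W=\sup_nh_n/j_n$, so that $W=d^{O(1)}$. Give $I_n$ the metric
\[
W\rho_n(x)|dx|\ \text{ on }\{|x|<h_n/2\},\qquad \rho_n(x)|dx|\ \text{ elsewhere}.
\]
This metric dominates the Euclidean one, and $I_n$ has length at most $\pi W$ in it. Let $\|F'\|$ denote the derivative in these metrics.

\begin{lemma}\label{lem:expansion}
In the interior of the branches,
\[
\|F'\|\ge\begin{cases}
2e^{-C\delta}&\text{on the bands},\\
2^{d/5}&\text{on the core},\\
2^{d/5}\,1.9^k&\text{on the collar},\\
c\,d\,1.9^k&\text{on the hole}.
\end{cases}
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:cheb}. On the core, $\|F'\|\ge c\Lambda_{n+d}/W$.

In the other two cases let $y=|F(x)|$. Then $\rho_n(x)\asymp\rho_{n'}(y)\asymp1$.

On the collar, \eqref{eq:outer} and $\rho_{n+d}(x_{n+d})\ge1/|x_{n+d}|$ give
\[
\|F'(x)\|\ge c\,1.9^k\,\frac{y}{W|x|}.
\]
If $|x|\le2^{-5d/4}$, then $y/|x|\ge2^{d/4}d^{-C}$ by \eqref{eq:landing}. Otherwise $|x_{n+d+1}|\asymp(\Lambda_{n+d}x)^2\ge2^{3d/2}d^{-C}$. Then $k=1$ and $y\ge2^{-d/2}d^{-C}$, so $y/|x|\ge2^{d/2}d^{-C}$. Either way the bound follows.

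On the hole we use Lemma~\ref{lem:geometry}(c). Suppose first that $|x|\ge h_n/2$, so that $|F'(x)|\ge c\,d\,1.9^k\,y/h_n$. If $y\ge h_{n'}/2$, we conclude by \eqref{eq:slow}. If $y<h_{n'}/2$, the metric contributes a factor $W$, and $Wy\ge Wj_{n'}\ge h_{n'}$. So we conclude in the same way.

Suppose finally that $|x|<h_n/2$. Then $\Gamma_n(|x|)\ge2^{-0.3d}$ by Lemma~\ref{lem:geometry}(b). So $k=0$ and
\[
\|F'(x)\|\ge c\,d\,\frac{2^{-0.3d}}{h_n}\cdot\frac{j_n}{Wh_n}\ge2^{d/2}.\qedhere
\]
\end{proof}

\section{The size of exceptional and hyperbolic sets}\label{sec:size}

Here we prove the two dimension estimates in Theorem~\ref{thm:B}. Let $E_0$ be the set of $x\in I_1$ for which the level of $F^N(x)$ does not tend to infinity as $N\to\infty$. The upper bound uses an exponential weight on the levels. This is a version of the drift arguments of \cite{BKNS,BT1}.

\begin{proposition}\label{prop:upper}
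We have $\dim_HE_0\le s(d,L)+o(1)$. If $L=1$, then $\dim_HE_0=O(1/\log d)$.
\end{proposition}

\begin{proof}
For $0<t\le1$ and $\beta\ge1$, let
\[
Z=\sup_n\sum_{U}\Big(\inf_U\|F'\|\Big)^{-t}\beta^{\,n-n'(U)} .
\]
The sum is over the branches $U\subset I_n$, and $n'(U)$ is the level of $F(U)$. By Lemma~\ref{lem:expansion},
\begin{equation}\label{eq:Z}
Z\le\frac{2^{1-t}e^{C\delta}}{\beta}+C\big(d^{-t}\beta^L+2^{-td/5}\big)\sum_{k\ge0}\big(1.9^t\beta\big)^{-k}.
\end{equation}

We claim that $Z<1$ implies $\dim_HE_0\le t$. An $N$-cylinder is the set of points of $I_1$ which follow a given sequence of $N$ branches. It is an interval on which $F^N$ is monotone. Its Euclidean length is at most $\pi W$ times the product of the numbers $(\inf_U\|F'\|)^{-1}$ along the sequence. So the $N$-cylinders $V$ which end at a level at most $n_1$ satisfy
\[
\sum_V|V|^t\le(\pi W)^t\beta^{n_1}Z^N .
\]
This is summable in $N$. Hence the points which lie in such cylinders for infinitely many $N$ form a set of zero $t$-dimensional Hausdorff measure. The union of these sets over $n_1$ is $E_0$, which proves the claim.

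Write $s=s(d,L)$ and fix $\eps>0$. We may assume $s+\eps\le1$. Take $t=s+\eps$ and $\beta=2^{1-s}$, so that $\beta^L=d^s$. Then \eqref{eq:Z} gives $Z\le2^{-\eps}+o(1)<1$.

If $L=1$, take $\beta=4$ and $t=C_0/\log d$. Then $Z\le\frac12+Ce^{-C_0}+o(1)$, which is less than $1$ for a large constant $C_0$.
\end{proof}

\begin{proposition}\label{prop:lower}
There is a compact, $f$-invariant, uniformly expanding set $H\subset I_1$ with $\dim_HH\ge s(d,L)-o(1)$. It carries an invariant probability $\mu$ with
\[
\frac{h(\mu)}{\int\log|f'|\,d\mu}\ge s(d,L)-o(1).
\]
\end{proposition}

\begin{proof}
We use orbits which fall through $N$ consecutive holes and then climb back through the bands. Fix $k\ge3$ and a level $n_0>Ld$ with $n_0\equiv1\bmod d$. Let $N$ be a large multiple of $d$, and put $n_1=n_0+NL$. Write $Y_n=[0.8h_n,0.9h_n]$ and $\xi=2^{-1.1d}$.

\emph{Falling.} By Lemma~\ref{lem:geometry}(b), $\Gamma_n(0.8h_n)>h_\nu$ and $\Gamma_n(0.9h_n)<\xi$. By Lemma~\ref{lem:geometry}(c), $u_n-\Gamma_n(\xi)\le Cd\,\xi^2/h_n^2=o(1)$. Therefore
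\begin{equation}\label{eq:fall}
\Gamma_n^{-1}([0.09,0.2])\subset[\xi,h_n],\qquad \Gamma_n^{-1}([\xi,h_\nu])\subset Y_n .
\end{equation}
Again by Lemma~\ref{lem:geometry}(c), $|\Gamma_n'|\le Cd$ on $\Gamma_n^{-1}([\xi,h_\nu])$, and $|\Gamma_n'|\asymp d$ on $\Gamma_n^{-1}(Y_\nu)$.

\emph{Climbing.} Pull $Y_{n_1}$ back by $\pm B_{n_1-1},\dots,\pm B_{n_0}$, in this order. We allow the sequences of signs which contain no $k$ consecutive minus signs and end with $+,-,-,+,+$. There are at least $2^{(1-1/k)(NL-5)}$ of them, and they give disjoint intervals.

As $d\to\infty$, the maps $B_m$ converge uniformly on $[-1,1]$ to $B(y)=\sqrt{(1-y)/2}$. In the coordinate $y=-\cos\vartheta$, with $\vartheta\in[0,\pi]$, the map $-B$ is $\vartheta\mapsto\vartheta/2$ and the map $+B$ is $\vartheta\mapsto\pi-\vartheta/2$. The last five signs lead to $\vartheta\in[17\pi/32,9\pi/16]$. So all our pullbacks end in $[0.09,0.2]$.

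A pullback can be close to $0$ only if the one two steps earlier is close to $-1$, and that requires a long run of minus signs. Hence all the pullbacks stay away from $0$ by a constant depending only on $k$. By \eqref{eq:cheb}, the forward map along any of these sequences has derivative $\asymp(2+o(1))^{NL}$, for fixed $k$.

\emph{The horseshoe.} Continue to pull back by $\Gamma_{n_0+L}^{-1},\Gamma_{n_0+2L}^{-1},\dots,\Gamma_{n_1}^{-1}$. By \eqref{eq:fall}, we obtain $p\ge2^{(1-1/k)(NL-5)}$ disjoint closed subintervals of $Y_{n_1}$. In the chart $\iota_{n_1}$, a single iterate of $f$ maps each of them diffeomorphically onto $Y_{n_1}$. For large $N$ its derivative has modulus greater than $2$, and at most
\[
\Delta=C_d\,(Cd)^N(2+o(1))^{NL},
\]
with $C_d$ independent of $N$. The resulting Cantor set has dimension at least $\log p/\log\Delta$. The same bound holds for the ratio of entropy to Lyapunov exponent of its measure of maximal entropy.

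Let $H$ be the orbit of this Cantor set under $f$, and let $\mu$ be the average of this measure along the orbit. As $N\to\infty$, the lower limit of $\log p/\log\Delta$ is at least
\[
\frac{(1-1/k)L\log2}{L\log(2+o(1))+\log(Cd)}=\Big(1-\frac1k\Big)s(d,L)-o(1).
\]
Since $k$ was arbitrary, the proposition follows.
\end{proof}

\section{Mixing and the attractor}\label{sec:attractor}

We now show that $f$ is exact on its core interval, and we identify the limit set of the orbits whose level tends to infinity. Put
\[
T=[-u_1,\Lambda_{d+1}^{-1}]\subset I_1 .
\]

\begin{lemma}\label{lem:critical}
All critical points of $f$ are real and simple, they lie in $I_1$, and $f(I_1)=T$. No critical point of $g$ or of $f$ is mapped to a critical point by a positive iterate. The sets $\omega_g(c_i)$ are all equal to one infinite set $\hat A$, which contains $c_1,\dots,c_d$.
\end{lemma}

\begin{proof}
If $g^k(c_i)$ were critical for some $k\ge1$, then $Q_n''(0)$ would vanish for every $n\equiv i \bmod d$ with $S_n>k$. This contradicts $a_n\ne0$. The statement for $f$ follows from the one for $g$.

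Each point of $I_{m+1}$ has two distinct $Q_m$-preimages in $I_m$. So for $1\le m\le d$, the equation $Q_{m-1}\circ\dots\circ Q_1(x)=0$ has $2^{m-1}$ solutions in $I_1$. By the first paragraph, different values of $m$ give different solutions. This accounts for all $2^d-1$ critical points of $f$.

The critical value of $f$ coming from $c_d$ is $\Lambda_{d+1}^{-1}$, which is the maximum of $f$. Those coming from $c_1$ and $c_2$ are $-u_1$ and $-u_2$. For $3\le n<d$ we have $M(n)>d+1$, so the value coming from $c_n$ has modulus at most $j_1$. Also $f(\pm b_1)=-i_1$. By \eqref{eq:u}, $f(I_1)=T$.

Finally, $g^{S_n}(c_i)=\iota_{n+1}(1)\to c_{i+1}$ as $n\to\infty$ with $n\equiv i\bmod d$. So $c_{i+1}\in\omega_g(c_i)$ for all $i$, and the sets $\omega_g(c_i)$ coincide. They are infinite because $c_i$ is recurrent and not periodic.
\end{proof}

We record that
\begin{equation}\label{eq:accumulate}
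\omega_g(x)\supset\hat A\qquad\text{for every }x\in I_1\setminus E_0 .
\end{equation}
This is clear if the $g$-orbit of $x$ hits a critical point. Otherwise infinitely many steps of its $F$-orbit are outside the core. Since $\iota_n(I_n)$ shrinks to the critical set, $\omega_g(x)$ then contains a critical point, and hence contains $\hat A$.

\begin{proposition}\label{prop:exact}
For every non-degenerate interval $U\subset I_1$ we have $f^k(U)=T$ for all large $k$.
\end{proposition}

\begin{proof}
We first show that some $g$-image of $U$ contains a critical point. Polynomials have no wandering intervals. So if no image contains one, every orbit in $U$ converges to a periodic orbit \cite[Lemma II.3.1 and Chapter IV, Theorem A]{MS}. Since $L\le\kappa\log d$, the number $s(d,L)$ is bounded away from $1$. By Proposition~\ref{prop:upper}, $U$ therefore contains a point outside $E_0$. This contradicts \eqref{eq:accumulate}.

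Hence some image of $U$ contains $\iota_n([0,0.38])$ or $\iota_n([-0.38,0])$ for some $n$. Recall that $Q_m(x)=1-2x^2+o(1)$ on bounded sets. So $Q_n([0,0.38])\supset[0.72,1]$. The next image contains $[Q_{n+1}(1),-0.04]$, and the one after that contains the interval between the critical orbit and $0$. This last property persists under all further folds up to $Q_{M-1}$, and the final image contains $[-\Lambda_Mu_n,1]$.

By \eqref{eq:u}, a later image of $U$ thus contains $\iota_\nu([0,0.38])$ or $\iota_\nu([-0.38,0])$. Since $\nu(n)<n$ for $n\ge2$, repeating this brings us to level $1$. For $n=1$ the same computation reads
\[
f([0,0.38])=f([-0.38,0])=T .
\]
As $[-0.38,0]\subset T$, it also shows that $f(T)=T$.
\end{proof}

For $m>d$, an \emph{$m$-block} is a piece of $g$-orbit of length $S_m$ which starts in $\iota_m(J_m)$. Put
\[
\eps_N=\sup\big\{|g^k(\iota_mJ_m)|:\ m\ge N,\ 0\le k\le S_m\big\}.
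\]

\begin{lemma}\label{lem:blocks}
We have $\eps_N\to0$ as $N\to\infty$. For $N>(L+1)d$, every $m$-block with $m\ge N$ is a concatenation of blocks with indices in $[N,N+d+L)$. Every orbit in $\hat A$ is, after a finite initial piece, an infinite concatenation of such blocks.
\end{lemma}

\begin{proof}
The intervals $g^k(\iota_mJ_m)$ lie in the compact forward invariant set $\bigcup_{i=0}^{d-1}g^i(I_1)$. Suppose that $\eps_N\not\to0$. Then a fixed non-degenerate interval $U$ in this set lies in such an interval for infinitely many $m$. Since $g^{S_m}(\iota_mJ_m)\subset\iota_{m+1-d}(I_{m+1-d})$, the interval $U$ has arbitrarily short images. This contradicts Proposition~\ref{prop:exact}.

By Proposition~\ref{prop:exist}, an $(n+d)$-block splits into blocks whose indices are those in \eqref{eq:times}. These lie in $[n-L,n+d)$. Splitting repeatedly gives the second assertion. It applies to arbitrarily long initial pieces of the critical orbits. The third assertion follows by passing to limits, because there are finitely many indices and the intervals $J_m$ are compact.
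\end{proof}

Let $A=\hat A\cap(\R\times\{1\})$. This is the set $\omega_f(0)\subset T$, and $0\in A$.

\begin{proposition}\label{prop:attractor}
The set $A$ is a Cantor set, $f|_A$ is minimal and uniquely ergodic, and $\omega_f(x)=A$ for every $x\in I_1\setminus E_0$.
\end{proposition}

\begin{proof}
A step of $F$ from a level $n>d$, outside the core, is a concatenation of blocks with indices at least $n$. Each such block stays within $\eps_n$ of a critical orbit. So $\omega_g(x)\subset\hat A$ for $x\notin E_0$. Together with \eqref{eq:accumulate}, this proves the last assertion.

By Lemma~\ref{lem:blocks}, every orbit in $\hat A$ accumulates on a critical point. Hence $\hat A$ is minimal for $g$, and $A$ is minimal for $f$. Being infinite, $A$ has no isolated points. If it contained an interval, it would equal $T$ by Proposition~\ref{prop:exact}, and so contain a fixed point. Thus $A$ is a Cantor set.

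For unique ergodicity, let $\varphi$ be uniformly continuous on $\R\times\Z/d\Z$, and let $\gamma_N$ be its maximal oscillation on intervals of length $\eps_N$. Let $\Sigma_m$ be the sum of $\varphi$ over the $m$-block which starts at the critical point. Fix a large $N$. Define $\Sigma_m^N=\Sigma_m$ for $N\le m<N+d+L$, and extend to larger $m$ by the linear recurrence in \eqref{eq:times}. By Lemma~\ref{lem:blocks}, the sum of $\varphi$ over any $m$-block with $m\ge N$ differs from $\Sigma_m^N$ by at most $\gamma_NS_m$.

In this range the recurrence has order $d+L$ and constant non-negative coefficients. The coefficients at the lags $d+L$ and $d+L-1$ are positive, so its companion matrix is primitive. By the Perron--Frobenius theorem, $\Sigma_m^N/S_m$ converges as $m\to\infty$. Since $\gamma_N\to0$, the sequence $\Sigma_m/S_m$ converges too, say to $\bar\varphi$. The average of $\varphi$ over any block of large index is therefore close to $\bar\varphi$. By Lemma~\ref{lem:blocks}, the Birkhoff averages of $\varphi$ converge to $\bar\varphi$ at every point of $\hat A$. So $g|_{\hat A}$ is uniquely ergodic, and hence so is $f|_A$.
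\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Property (a) is given by Lemma~\ref{lem:critical} and Proposition~\ref{prop:exact}. Property (b) and the inclusion $E\subset E_0$ are given by Proposition~\ref{prop:attractor}. Since $0\in A$, every compact invariant subset of $T$ without critical points lies in $E$. The set $H$ of Proposition~\ref{prop:lower} is such a set, because $H=f(H)\subset T$. The dimension estimates now follow from Propositions~\ref{prop:upper} and~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $s'\in(0,1)$ with $|s-s'|<\eps$, and take $L=\lceil\frac{s'}{1-s'}\log_2d\rceil$. Then $s(d,L)\to s'$, and Theorem~\ref{thm:B} applies for large $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:logistic}]
Take $L=1$. All zeros of $f'$, and hence of $f''$, lie in $I_1$. So $|f|$ is increasing and convex on $[b_1,\infty)$, and $|f(b_1)|<b_1$. Thus there is a unique $z_1>b_1$ with $f(z_1)=-z_1$. Points with $|x|<z_1$ eventually enter $I_1$, and hence $T$. Points with $|x|>z_1$ tend to infinity.

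Put $z_{i+1}=-q_i(z_i)$, so that $z_{d+1}=z_1$. The critical orbits are bounded, so $q_i(0)\le z_{i+1}$. Identify each $[-z_i,z_i]$ with $[0,1]$ by an increasing affine map. Then $q_i$ becomes $x\mapsto p_ix(1-x)$ with $p_i\in(0,4]$. Taking preimages under a non-constant polynomial preserves meagreness and does not increase Hausdorff dimension. So the corollary follows from Theorem~\ref{thm:B}.
\end{proof}

\section{The pressure function}\label{sec:pressure}

Write $\chi(\mu)=\int\log|f'|\,d\mu$. By exactness, $T$ is contained in the Julia set of $f$. We use three facts about an ergodic invariant probability $\mu$ on the Julia set of a rational map:
\begin{itemize}
\item $\chi(\mu)\ge0$ (Przytycki \cite{Prz});
\item $h(\mu)\le2\chi(\mu)$ (Ruelle's inequality \cite{Rue});
\item if $h(\mu)>0$, then every set of full measure has Hausdorff dimension at least $h(\mu)/\chi(\mu)$ (Ma\~n\'e \cite{Man}).
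\end{itemize}

\begin{lemma}\label{lem:zero}
We have $\chi(\mu_A)=h(\mu_A)=0$.
\end{lemma}

\begin{proof}
We have $e^{-1.6m}\le|r_m|\le1$. So by \eqref{eq:conj} and \eqref{eq:reg}, the derivative of $g^{S_m}$ along an $m$-block has modulus at most $C_de^{1.6m}$. By \eqref{eq:times}, $S_m\ge2^{m/d-1}$. Lemma~\ref{lem:blocks} now gives, for $y\in\hat A$ and all large $N$,
\[
\liminf_{k\to\infty}\frac1k\log|(g^k)'(y)|\le\sup_{m\ge N}\frac{\log C_d+1.6m}{2^{m/d-1}} .
\]
The right side tends to $0$ as $N\to\infty$. By Birkhoff's theorem $\chi(\mu_A)\le0$, and the first two facts finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pressure}]
It suffices to take the supremum defining $P$ over ergodic measures. The function $P$ is non-increasing and lower semicontinuous, and $P\ge0$ by Lemma~\ref{lem:zero}.

Let $\mu\ne\mu_A$ be ergodic. Points outside $E$ are generic for $\mu_A$, so $\mu(E)=1$. Hence $h(\mu)\le\chi(\mu)\dim_HE$. It follows that $P(t)=0$ for $t\ge\dim_HE$.

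On the other hand, the measure in Proposition~\ref{prop:lower} gives $P(t)>0$ for $t<s(d,L)-o(1)$. So the first zero $t_1$ of $P$ equals $s(d,L)+o(1)$. Since $P$ is positive to the left of $t_1$ and vanishes to the right, it is not real analytic at $t_1$. Density follows by choosing $L$ as in the proof of Theorem~\ref{thm:A}.
\end{proof}

\end{document}
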